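\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{a4,amsmath,amssymb,amsthm}

\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\C{\mathbb{C}}\def\PP{\mathbb{P}}
\def\CO{\mathcal{O}}\def\hh{\mathfrak{h}}\def\eps{\varepsilon}
\def\rM{{\rm M}}\def\sz{{\rm sz}}\def\NT{{\rm NT}}\def\Jac{{\rm Jac}}
\def\Wr{{\rm Wr}}\def\hF{h_{\rm Fal}}\def\bT{{\bf T}}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemme}[theor]{Lemma}
\begin{document}
\title{An explicit constant in the Tate--Voloch theorem for abelian varieties
over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\small{\bf Abstract}\end{center}
{\small
By a theorem of Scanlon, the torsion points of an abelian variety $A$ over
$\overline{\Q}_p$ that lie outside a subvariety $V$ keep a positive distance
from it. We give a formula for a lower bound. It holds in all dimensions, for
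all primes, reduction types and torsion points, and it does not require a model
over a number field. When there is such a model, the logarithm of the bound is
polynomial in $p$ and in the heights. At primes of good reduction it is linear
in the heights, which is optimal.}

\begin{center}\small{\bf R\'esum\'e}\end{center}
{\small
Nous minorons explicitement la distance $p$-adique d'une sous-vari\'et\'e d'une
vari\'et\'e ab\'elienne sur $\overline{\Q}_p$ aux points de torsion qu'elle ne
contient pas, sans hypoth\`ese de bonne r\'eduction et sans supposer les
donn\'ees alg\'ebriques sur $\Q$.}

\section{Introduction}

Consider a closed subvariety $V$ of an abelian variety $A$ over $\C_p$. Tate and
Voloch \cite{TV} conjectured that the $p$-adic distance $d_p(T,V)$ admits a
lower bound $M_V>0$ as $T$ runs over the torsion points outside $V$. Scanlon
\cite{Sc1,Sc2}, building on Hrushovski \cite{Hr}, proved this when $A$ is
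defined over $\overline{\Q}_p$. Corpet \cite{Co} found an algebraic proof when
$V$ is also defined over $\overline{\Q}_p$. These proofs give no value for
$M_V$. See \cite{Vo} for a survey.

R\"ossler \cite{Ro} obtained a value when $V$ is a curve of genus $g\geqslant2$
over a number field, embedded in its Jacobian. In his main theorem $p$ is odd,
unramified and of good reduction. The point $T$ has order prime to $p$ and is
unramified at the bad primes, and $(g-1)T$ avoids an exceptional set. The
conclusion is $d_p(T,V)\geqslant p^{-1-D\cdot H_p}$, where $D$ is an Arakelov
invariant and $\log H_p$ grows like $p^{2g+1}\log p$.

The aim of this paper is to give a formula for $M_V$ for every pair $(A,V)$ over
$\overline{\Q}_p$, with no condition on $p$ or $T$. The formula is uniform in
$A$ and $V$. For a fixed pair over a number field it replaces $H_p$ by a
polynomial in $p$. In general it involves a measure of algebraic independence of
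the parameters on which $(A,V)$ depends.

The proof is a descent. If $T$ is very close to a subvariety, then so are its
conjugates under the local Galois group, and the linear relations between these
conjugates bring $T$ close to a smaller subvariety. One ends with a torsion
coset, which must contain $T$. The sources of relations are those used by
Corpet: Boxall's argument, the unipotence of inertia, and the characteristic
polynomial of Frobenius. His proof relies on noetherianity and ultrafilters.
Here the descent has a number of steps bounded in terms of $\dim A$, and each
step is measured with Chow forms. Tame and wild inertia are treated together by
means of arithmetic progressions. For a curve in its Jacobian, a differential
equation reduces the number of steps to an absolute constant.

We now state the formula. Let $F$ be a finite extension of $\Q_p$, with
ramification index $e$ and residue field of cardinality $q$. Let $K\subset F$ be
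a finitely generated field. Let $t$ be a transcendence basis of $K$ over $\Q$
made of elements of $\CO_F$; it is empty if $K$ is a number field.

Let $A$ be a principally polarized abelian variety of dimension $g$ over $K$. We
assume that $A[12]\subset A(K)$ and that the theta embedding of $A$, recalled
below, is defined over $K$. Classically, both conditions hold once $A[24]$ is
rational. Since every abelian variety embeds in a principally polarized one,
every pair over $\overline{\Q}_p$ fits into this setting. Let $m$ be the
exponent of the group of geometric components of the special fibre of the
N\'eron model of $A_F$. Thus $m=1$ in the case of good reduction.

\begin{theor}\label{main}
Let $V\subset A$ be a closed subvariety of dimension $n$, defined over $K$. Put
$\kappa=(3g)^{8(g+1)(n+1)}$ and
$$
S=(2\,q\,e\,m\deg V)^{\kappa}\cdot[K:\Q(t)]\cdot\big(1+h_\theta(A)+h(V)\big).
$$
Every torsion point $T\in A(\C_p)$ that is not on $V$ satisfies
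$$
d_p(T,V)>\mu_t(S).
$$
In particular $d_p(T,V)>\exp(-S)$ if $K$ is a number field. If $V$ is a smooth
curve of genus $g\geqslant2$ embedded in its Jacobian, one may take
$\kappa=(3g)^{24}$.
\end{theor}

Over a number field the invariants are controlled by the stable Faltings height
$\hF$ and by the N\'eron--Tate height $\NT$ attached to a symmetric theta
divisor.

\begin{prop}\label{inv}
Suppose that $K$ is a number field and that $F$ is its completion. Put
$h_0=\max(1,\hF(A))$. There is an effectively computable $c=c(g)$ such that
$$
h_\theta(A)\leqslant c\,h_0,\qquad m\leqslant\big(c\,[K:\Q]\,h_0\big)^g.
$$
If $V$ is the image of the embedding $j:C\to\Jac(C)=A$ given by a rational point
of a curve of genus $g\geqslant 2$, then $\deg V=4g$ and
$h(V)\leqslant c\,\big(h_0+\NT(j(\omega_C))\big)$.
\end{prop}

{\it The theta embedding} $A\hookrightarrow\PP^{4^g-1}$ is given, in terms of a
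complex embedding of $K$ and a period matrix $\Omega$, by
$z\mapsto(\theta_a(2z,\Omega))_a$, where $a$ runs over the characteristics in
$\{0,\frac12\}^{2g}$. The degree of $V$ is the sum of the degrees of its
geometric components in this embedding.

{\it The distance} between two points of a projective space over $\C_p$, with
coordinate vectors $x,y$ of norm $1$, is $\max|x_iy_j-x_jy_i|$, where $|p|=1/p$.
We put $d_p(x,V)=\inf_{y\in V(\C_p)}d_p(x,y)$ and $d_p(x,\emptyset)=1$. In the
situation of \cite{Ro} this is the distance used there (see \S2.2).

{\it The function $\mu_t$} is defined as follows. For $Q\neq0$ in the polynomial
ring $\Z[t]$, let $\sz(Q)=\deg Q+\log\rM(Q)$, where $\rM$ is the Mahler measure.
Then
$$
\mu_t(S)=\min\{\,|Q(t)|\ :\ Q\neq0,\ \sz(Q)\leqslant S\,\}.
$$
This is a minimum of finitely many positive numbers. If $t$ is empty, then
$\mu_t(S)\geqslant\exp(-S)$.

{\it The height $h$} is the absolute logarithmic Weil height if $t$ is empty. In
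general we use its standard extension (cf. \cite{Mo,CM}). The places of $\Q(t)$
are:
\begin{itemize}
\item the $\ell$-adic Gauss norms, and $Q\mapsto\exp(\deg Q)$;
\item $Q\mapsto\exp(-\sz(P)\,{\rm ord}_PQ)$, for $P\in\Z[t]$ irreducible and
non-constant, taken up to sign;
\item evaluation at the points of the complex unit torus with algebraically
independent coordinates.
\end{itemize}
The last family carries the Haar probability measure, and every other place has
mass $1$. The product formula holds. It passes to finite extensions with the
usual weights, and we put $h(x)=\int\log\max_i|x_i|_w\,dw$ for a projective
point over the algebraic closure $\overline K\subset\C_p$. The number
$h_\theta(A)$ is the height of the origin of $A$. The number $h(V)$ is the
essential minimum, that is, the infimum of the $H$ for which the points of
height at most $H$ are Zariski dense in $V$.

{\it The case of curves.} For a curve over a number field, the two statements
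give
\begin{equation}\label{curve}
-\log d_p(T,C)\leqslant c'(g)\,(qem)^{(3g)^{24}}\,[K:\Q]\,
\big(h_0+\NT(j(\omega_C))\big)
\end{equation}
at every finite place and for every torsion point $T\notin C$.

{\it Sharpness.} The linear dependence on the height in (\ref{curve}) is
optimal. In Theorem \ref{main}, a positive power of $q$ is necessary, even for
curves of genus $2$. We do not know whether it is necessary for a fixed curve
over a number field. The exponent $\kappa$ has not been optimized, and for small
$p$ the bound of \cite{Ro} can be numerically better where it applies. We prove
nothing about pairs that are not defined over $\overline{\Q}_p$.

Section 2 collects the tools. Section 3 contains the proofs of Theorem
\ref{main} and Proposition \ref{inv}. Section 4 proves the two sharpness claims.

\section{Preliminaries}

Throughout we put
$$
N=4^{2g^2},\qquad\hh=1+h_\theta(A)+h(V),\qquad
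\eps(s)=\mu_t\big(s\,[K:\Q(t)]\,\hh\big).
$$
The function $\eps$ is non-increasing and $\eps(\log p)\leqslant|p|$. Since
$\sz$ is additive, $\eps(s+s')\leqslant\eps(s)\eps(s')$.

Our varieties are defined over $\overline K$ and lie in projective spaces with
at most $N$ coordinates. This applies to $A^k$ for $k\leqslant2g$, in its Segre
embedding, where the distance is the maximum of the distances in the factors. We
write $K(Y)$ for the field of definition of $Y$.

\subsection{Chow forms, after Yu. Nesterenko, P. Philippon and S. Zhang}

Let $f\neq0$ be a form, or a tuple of forms, over $\overline K$. At an
ultrametric place $w$, let $\|f\|_w$ be the largest absolute value of a
coefficient. At an archimedean place, let it be the supremum on the unit
polydisc. Put
$$
h(f)=\int\log\|f\|_w\,dw,\qquad h^+(f)=\int\log^+\|f\|_w\,dw.
$$
The symbol $\|f\|$ without index is the Gauss norm over $\C_p$. We call $f$
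{\it normalized} if $\|f\|=1$ and some coefficient equals $1$. In that case
$h^+(f)=h(f)$.

If $f$ is defined over a finite extension $E$ of $K$, we have the Liouville
inequality
\begin{equation}\label{liou}
\|f\|\geqslant\eps\big([E:K]\,h^+(f)/\hh\big).
\end{equation}
Indeed, let $\alpha\neq0$ be a coefficient, and let $\sum_{i\leqslant d}Q_iX^i$
be its primitive minimal polynomial over $\Z[t]$. Gauss's lemma and Jensen's
formula give $\sz(Q_0)\leqslant d\,h^+(\alpha)$. Moreover
$|\alpha|\geqslant|Q_0(t)|$, because all the $Q_i(t)$ are integral.

For a single form in $\nu$ variables, define $h_\rM(f)$ by using the Mahler
measure at the archimedean places. This height is additive and non-negative. By
\cite[Lemme 1.13]{Ph},
\begin{equation}\label{mahler}
h_\rM(f)\leqslant h(f)\leqslant h_\rM(f)+\deg f\cdot\log\nu.
\end{equation}

Let $Y$ be irreducible, of dimension $r$ and degree $D$. Let
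$R_Y(u_0,\dots,u_r)$ be its normalized Chow form, the $u_i$ being linear forms.
For fixed $u_1,\dots,u_r$ it factors as
\begin{equation}\label{fact}
R_Y(u_0,\dots,u_r)=c\prod_{j=1}^Du_0(z_j),\qquad z_j\in Y.
\end{equation}
The next lemma is a weak form of Zhang's inequalities \cite{Zh2}. We include a
proof that is valid for our heights.

\begin{lemme}\label{zhang}
One has $h(Y)\leqslant h(R_Y)\leqslant N^5D\,(1+h(Y))$.
\end{lemme}
\begin{proof}
Suppose that the coefficients of $u_1,\dots,u_r$ are roots of unity and that
$c\neq0$. Then (\ref{fact}) gives $\sum h(z_j)\leqslant h(R_Y)$. The points
$z_j$ obtained in this way are dense in $Y$. This proves the first inequality.

Let $H>h(Y)$. The form $R=R_Y$ has degree $D'=(r+1)D$ in $\nu\leqslant N^2$
variables. Consider the points $(S_0z,\dots,S_rz)$, where $z\in Y$ has height at
most $H$ and the $S_i$ are skew-symmetric matrices with roots of unity off the
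diagonal. They have height at most $H+\log N$ and are dense in $\{R=0\}$.

Put $L=\nu D'$. Let $a$ and $b$ be the numbers of monomials of degrees $L-D'$
and $L$. Then $b/a\leqslant(\nu/(\nu-1))^{\nu-1}\leqslant3$ and
$b\leqslant N^{2L}$. Let $\eta$ be the height of the Pl\"ucker vector of the
space of multiples of $R$ of degree $L$, with Euclidean norms at the archimedean
places. The annihilator of this space has the same height, and it has a basis of
$b-a$ evaluations at points as above. Hence
$\eta\leqslant2aL(H+2\log N)$.

On the other hand $\eta\geqslant a\,h_\rM(R)$. To see this, use the basis formed
by the products of $R$ with the monomials, in lexicographic order. At the
ultrametric places apply Gauss's lemma. At an archimedean place, each
Gram--Schmidt vector is the product of $R$ with a polynomial of leading
coefficient $1$, so its norm is at least $\rM(R)$.

Thus $h_\rM(R)\leqslant2N^3D(H+2\log N)$, and (\ref{mahler}) concludes the
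proof.
\end{proof}

The following is a variant of the metric B\'ezout inequalities of \cite{Ne,Ph}.

\begin{lemme}\label{cut}
Let $f$ be a form of degree $\delta\geqslant1$ with $\|f\|\leqslant1$, not
vanishing identically on $Y$. Let $E$ be a finite extension of $K$ over which
$Y$ and $f$ are defined, and put $H=\delta\,h(R_Y)+D\,h^+(f)$. Every component
$W$ of $Z=Y\cap\{f=0\}$ satisfies
$$
[E(W):E]\deg W\leqslant D\delta,\qquad h(R_W)\leqslant H+N^2D\delta.
$$
For every vector $x$ of norm $1$ over $\C_p$,
$$
d_p(x,Z)^{D\delta}\cdot\eps\big([E:K]H/\hh\big)\leqslant
\max\big(d_p(x,Y),|f(x)|\big).
$$
\end{lemme}
\begin{proof}
In the notation of (\ref{fact}), the resultant
$R(u_1,\dots,u_r)=c^\delta\prod f(z_j)$ is a polynomial over $E$. It is a Chow
form of the intersection cycle, which has degree $D\delta$; if $r=0$ it is a
non-zero constant \cite{Ne,Ph}. At any place $w$, take the $u_i$ in the unit
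polydisc and the $z_j$ of norm $1$. Then $|c|_w\leqslant\|R_Y\|_w$, so
$\|R\|_w\leqslant\|R_Y\|_w^\delta\|f\|_w^D$ and $h^+(R)\leqslant H$. The
assertions on $W$ follow, using (\ref{mahler}).

Now work over $\C_p$. Write $\|\cdot\|_x$ for the supremum over integral linear
forms $u_i$ that vanish at $x$. For $z_j$ of norm $1$ we have
$\|\prod u_0(z_j)\|_x=\prod d_p(x,z_j)$, since the residue field is infinite.
Also $\|R_Y\|_x\leqslant d_p(x,Y)$, since an integral linear form vanishing at
$x$ is within $d_p(x,y)$ of one vanishing at $y$. So if $u_1,\dots,u_r$ are
integral and vanish at $x$, then
$$
|c|\prod d_p(x,z_j)\leqslant d_p(x,Y),\qquad
|f(z_j)|\leqslant\max\big(|f(x)|,d_p(x,z_j)\big)\leqslant1.
$$
It follows that $\|R\|_x\leqslant\max(d_p(x,Y),|f(x)|)$.

By (\ref{liou}), it remains to show that
$\|R\|_x\geqslant\|R\|\,d_p(x,Z)^{D\delta}$. This is clear if $r=0$. Otherwise
choose integral $u_i$ with $|R(u_1,\dots,u_r)|=\|R\|$. As $R$ is invariant under
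${\rm SL}_r(\CO_{\C_p})$, we may assume that $u_2,\dots,u_r$ vanish at $x$.
Factor $R$ with respect to $u_1$ as in (\ref{fact}), with points of $Z$ of norm
$1$. The constant has absolute value $\|R\|$, and taking the supremum over the
$u_1$ that vanish at $x$ gives the claim.
\end{proof}

\subsection{The group law in theta coordinates, after B. Riemann and D. Mumford}

Let $\vartheta$ be the normalized coordinate vector of the origin, with
$\vartheta_o=1$. Let $\pi$ be the product of its non-zero entries, and put
$\beta=4^g\pi^2$ and $\gamma=|\beta|$. By (\ref{liou}) we have
$\gamma\geqslant\eps(N)$.

Let $x,y,x^+,x^-$ be the theta vectors of $z,z',z+z',z-z'$, all scaled by the
same factor as $\vartheta$. Riemann's formula \cite[II.6]{Mu} gives identities
\begin{equation}\label{riem}
2^gx^+_ax^-_b\vartheta_c\vartheta_{c'}=\sum\pm x_*x_*y_*y_*,\qquad
2^gx_a^2y_b^2=\sum\pm x^+_*x^-_*\vartheta_*\vartheta_*,
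\end{equation}
the first whenever $a+b+c+c'\in\Z^{2g}$. Each sum has $4^g$ terms, and the stars
stand for indices that we need not specify.

For any $a,b$ one can choose $c,c'$ with $\vartheta_c\vartheta_{c'}\neq0$.
Otherwise $\theta_0(z)\theta_{a+b}(z)$ would vanish on $A[2]$. It is a section
of a bundle algebraically equivalent to $2\Theta$. The theta group acts
irreducibly, so all sections of this bundle would vanish on $A[2]$. But the
bundle has no base point.

Multiplying the first sum by $\pi^2/\vartheta_c\vartheta_{c'}$, we obtain a
matrix $G=(G_{ab})$ of forms of bidegree $(2,2)$ over $K$, with
$\|G\|\leqslant1$ and $h(G)\leqslant2\cdot4^g\hh$. If $x,y$ represent
$P,P'\in A$, then $G(x,y)$ represents the Segre image of $(P+P',P-P')$. The
second identity becomes
$\beta x_a^2y_b^2=\sum\pm G_{**}(x,y)\vartheta_*\vartheta_*$. Hence
$\|G(x,y)\|\geqslant\gamma$ when $\|x\|=\|y\|=1$, and therefore
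\begin{equation}\label{lip}
d_p(P+U,P'+U)\leqslant\gamma^{-1}d_p(P,P')\qquad(P,P',U\in A^k(\C_p)).
\end{equation}
The second identity with $z=z'$ also gives
$4h(P)\leqslant h(2P)+3h_\theta(A)+g\log4$. By iteration,
\begin{equation}\label{tate}
h(P)\leqslant\liminf_l4^{-l}h(2^lP)+h_\theta(A)+g.
\end{equation}
In particular torsion points have height at most $g\hh$.

Suppose for a moment that $p$ is odd and that the reduction is good. The
$\theta_a(2z)$ span a lattice that is stable under a finite Heisenberg
$2$-group, which acts irreducibly modulo $p$. This lattice is therefore
homothetic to the lattice of sections over the abelian scheme, and the theta
embedding extends to a closed immersion of that scheme. By Hensel's lemma, $d_p$
is then the distance of \cite{Ro} for a curve with good reduction.

An {\it affine map} $\psi:A^k\to A^{k'}$, with $k,k'\leqslant2g$, is a
non-constant map whose components have the form $\sum_la_{il}P_l+T_i$, with
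$a_{il}\in\Z$ and $T_i$ torsion. Its {\it length} is
$\max_i(1+\sum_l|a_{il}|)$.

\begin{lemme}\label{maps}
Let $\psi$ have length at most $\Delta$. There are normalized tuples of forms
$\Psi$, defined over the field of definition of $\psi$, with
$\deg\Psi\leqslant N^2\Delta^2$ and $h(\Psi)\leqslant N^2\Delta^2\hh$, and with
the following property. At any $P\in A^k$, each $\Psi$ is zero or represents
$\psi(P)$, and at least one is non-zero.
\end{lemme}
\begin{proof}
The maps $\pm P_l$ are represented by linear forms with entries $0,\pm1$, and
the $T_i$ by constants of height at most $g\hh$. Each component of $\psi$ is a
sum of at most $\Delta$ such terms. Add them along a binary tree of depth
$\lceil\log_2\Delta\rceil$, using all choices of a column of $G$ at each node.
Each level multiplies the bounds for the degree and for
$h+\frac23\,4^g\hh$ by at most $4$. We reach degree at most $4\Delta^2$ and
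height at most $4^{g+1}\Delta^2\hh$. Finally take the tensor product of the $k'$
components.
\end{proof}

\begin{lemme}\label{discrete}
Let $Z\subset A^k$ be a translate of an algebraic subgroup $H$ by a torsion
point. A torsion point $T$ with $d_p(T,Z)<|p|^3\gamma^3$ lies on $Z$.
\end{lemme}
\begin{proof}
By (\ref{lip}) there is $P\in Z(\C_p)$ such that $U=T-P$ satisfies
$d_p(U,0)<|p|^3\gamma^2$. Some positive multiple of $U$ lies in $H$. We must
show that $U\in H$.

Near the origin of each factor use the coordinates $\xi=x/x_o-\vartheta$. Since
$|G_{oo}(\vartheta,\vartheta)|\geqslant\gamma$, the quotients
$G_{ao}/G_{oo}-\vartheta_a$ express addition by power series $\Phi(\xi,\xi')$
without constant term, whose coefficients of degree $l$ are bounded by
$\gamma^{-l}$. Put $\xi'=\xi(U)$. On points of $A^k$, translation by $U$ is
given by
$$
\xi\longmapsto\xi+\xi'+\big(\Phi(\xi,\xi')-\Phi(\xi,0)-\Phi(0,\xi')\big).
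$$
Every term in the bracket involves both $\xi$ and $\xi'$. So on the polydisc of
radius $|p|\gamma^2$ this map differs from the identity by at most $\|\xi'\|$.
After rescaling to the unit polydisc, it is congruent to the identity modulo
$p^2$.

By \cite[Th. 1]{Po}, the $l$-th iterate of an analytic self-map of the unit
polydisc that is congruent to the identity modulo $p^c$, with $c>1/(p-1)$, is
given by restricted power series in $l$. Hence an equation of $H$, evaluated at
$lU$, is a restricted power series in $l$. It has infinitely many zeros, so it
vanishes at $l=1$.
\end{proof}

\subsection{Inertia and Frobenius, after J. Boxall, R. Pink and D. R\"ossler}

Since $A[12]$ is rational, $A_F$ has semistable reduction \cite[IX, 4.7]{SGA}.
For the same reason all endomorphisms of $A$, and hence all abelian
subvarieties, are defined over $K$ \cite{Si}. The group
${\rm Gal}(\overline F/F)$ preserves distances and heights. Let $I$ be its
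inertia subgroup and let $\sigma$ be a lift of the $q$-power Frobenius.

The identity component of the special fibre is semiabelian. By Weil's theorem,
its Frobenius is killed by a monic $\chi\in\Z[X]$ whose complex roots have
modulus $q^{1/2}$ or $q$. After multiplication by a power of $X-q$, we may take
$\deg\chi=2g$. The sum of the absolute values of its coefficients is at most
$(2q)^{2g}$.

The next lemma combines Boxall's argument \cite{Bo} with a quantitative form of
the Galois equation in \cite[\S2]{Co}.

\begin{lemme}\label{galois}
Let $I'\subset I$ be an open subgroup of index $\iota$.

{\rm(i)} Let $A'$ be a quotient of $A$ defined over the fixed field of $I'$, and
suppose that $I'$ acts trivially on $A'[2p]$. If a torsion point $T\in A'$ is
not fixed by $I'$, there is $\tau\in I'$ with $(\tau-1)T\neq0$ and
$(\tau-1)^2T=0$.

{\rm(ii)} If a torsion point $T\in A$ is fixed by $I'$, then $\chi(\sigma)T$ has
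order at most $2em\,\iota^{2g+2}$.
\end{lemme}
\begin{proof}
(i) By semistability, $(\tau-1)^2$ kills the torsion of order prime to $p$ for
all $\tau\in I'$ \cite[IX, 3.5]{SGA}. So for every prime $\ell$, including $p$,
the action of $\tau$ on $A'[\ell^l]$ has $\ell$-power order.

Choose $\tau$ moving $T$, and replace it by a power so that the orbit of $T$ has
prime length $\ell$. Then only the $\ell$-primary part of $T$ moves. If
$\ell\neq p$ we are done. If $\ell=p$, the point $(\tau-1)T$ is killed by
$1+\tau+\dots+\tau^{p-1}$. As $\tau\equiv1\pmod{2p}$, this operator is $p$ times
an automorphism of the $p$-adic Tate module. So $(\tau-1)T$ lies in $A'[p]$ and
is fixed by $\tau$.

(ii) The group of components is the cokernel of the monodromy pairing, which is
multiplied by $\iota$ over the fixed field of $I'$
\cite[IX, 10.3.5 and 11.5]{SGA}. So $\iota mT$ reduces into the identity
component, and $U=\chi(\sigma)\iota mT$ lies in the formal group. It has order
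$p^l$ for some $l$. It is defined over a field of absolute ramification index
$e'\leqslant e\iota^{2g+1}$.

Let $v$ be the minimum of the valuations of the formal coordinates, with
$v(p)=1$. Then $v(pU)\geqslant\min(v(U)+1,p\,v(U))$, and a non-zero torsion
point has $v\leqslant1/(p-1)$. If $l\geqslant1$ we get
$1/e'\leqslant v(U)\leqslant1/(p^{l-1}(p-1))$. Hence $p^l\leqslant2e'$.
\end{proof}

\begin{lemme}[cf. Pink--R\"ossler \cite{PR}]\label{pr}
Let $\phi$ be an isogeny of $A^k$ such that $\phi^a-1$ is an isogeny for all
$a\geqslant1$. Let $Z$ be irreducible, and suppose that $\phi(Z)=Z+T_0$ with
$T_0$ torsion. Then $Z$ is a torsion translate of an abelian subvariety.
\end{lemme}
\begin{proof}
The stabilizer of $Z$ is stable under $\phi$. After dividing by it we may assume
that it is trivial. Then $Z$ is of general type (Ueno), so its dominant self-map
$\phi-T_0$ has finite order $a$ (Kobayashi--Ochiai). Thus $(\phi^a-1)(Z)$ is a
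torsion point, and so is $Z$.
\end{proof}

\section{Proof of \ref{main} and \ref{inv}}

We start with Theorem \ref{main}. We may assume that $n<g$. Put
$$
\rho=(3g)^4,\qquad\Delta_0=2qem\deg V\geqslant4,\qquad
\Delta_i=\Delta_0^{\rho^i}.
$$
Let $L=2(g+1)n+3$ in general, and $L=5$ for a curve in its Jacobian. In both
cases $\rho^{L+1}\leqslant\kappa$. For $1\leqslant i\leqslant L$ put
$$
s_i=\Delta_1\prod_{i<l\leqslant L}\Delta_l.
$$
Then $s_1\leqslant\Delta_0^\kappa$ and $\Delta_1\geqslant N^{40}$. Moreover
$\eps(s_i)\leqslant\eps(\Delta_1)<|p|^3\gamma^3$, which is the threshold in
Lemma \ref{discrete}.

The {\it complexity} of an irreducible $Y\subset A^k$ is
$$
c(Y)=\max\big([K(Y):K],\ \deg Y,\ h(R_Y)/\hh\big).
$$
It is invariant under Galois conjugation. We say that a pair $(x,Y)$ {\it has
level $i$} if $c(Y)\leqslant\Delta_i$ and $d_p(x,Y)\leqslant\eps(s_i)$.

Lemma \ref{zhang} controls products and projections. A product of at most $2g$
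subvarieties of $A$ of complexity at most $\Delta_i$ has degree at most
$(2g)^{2g^2}\Delta_i^{2g}$ and essential minimum at most $2g\Delta_i\hh$. Its
complexity is therefore at most $\Delta_i^{2g+3}\leqslant\Delta_{i+1}$.
Projection to a factor increases neither the degree nor the essential minimum,
so
\begin{equation}\label{proj}
c({\rm pr}_1W)\leqslant2N^5c(W)^2.
\end{equation}

Each step of the descent is an application of the following statement.

\begin{prop}\label{step}
Let $(x,Y)$ have level $i<L$, with $Y\subset A^k$ and $\dim Y<2g^2$. Let
$Y'\subset A^{k'}$ be irreducible with $c(Y')\leqslant\Delta_i$. Let
$\psi_j:A^k\to A^{k'}$ be affine maps of length at most $\Delta_i$, all defined
over one extension of $K$ of degree at most $\Delta_i$. Suppose that
$$
d_p(\psi_j(x),Y')\leqslant\gamma^{-1}\eps(s_i)\quad\text{for all }j.
$$
Then $Y\cap\bigcap_j\psi_j^{-1}(Y')$ has an irreducible component $W$ such that
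$(x,W)$ has level $i+1$ and $c(W)\leqslant\Delta_i^{8g^2}$.
\end{prop}
\begin{proof}
Write $\Delta=\Delta_i$ and $r=\dim Y$. All the data are defined over a field
$E$ with $[E:K]\leqslant\Delta^3$.

Expand $R_{Y'}(S_0X,S_1X,\dots)$ in the entries of generic skew-symmetric
matrices $S_l$. The non-zero coefficients are forms in $X$ whose common zero set
is $Y'$. They have degree at most $N\Delta$ and height at most $N^2\Delta\hh$.
Normalize them and compose them with the tuples of Lemma \ref{maps}. We get a
family $\mathcal F$ of forms over $E$ that cuts out $\bigcap\psi_j^{-1}(Y')$ in
$A^k$. Taking $\|x\|=1$, every $f\in\mathcal F$ satisfies
$$
\|f\|\leqslant1,\quad\deg f\leqslant\Delta^4,\quad
h^+(f)\leqslant\Delta^4\hh,\quad
|f(x)|\leqslant\gamma^{-1}\eps(s_i)\leqslant\eps(s_i/\Delta).
$$

Call a {\it chain} a sequence $Y=Y_0\supset Y_1\supset\cdots$ in which $Y_{l+1}$
is a component of $Y_l\cap\{f_l=0\}$, for some $f_l\in\mathcal F$ that does not
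vanish on $Y_l$. Let $E_l=E(Y_1,\dots,Y_l)$. Lemma \ref{cut} gives by induction,
for $l\leqslant r$,
$$
[E_l:E]\deg Y_l\leqslant\Delta^{4l+1},\qquad
h(R_{Y_l})\leqslant(1+2N^2l)\,\Delta^{4l+1}\hh.
$$
Every component of $Y\cap\bigcap\psi_j^{-1}(Y')$ is the end of a chain. Its
complexity is thus at most $\Delta^{4r+4}\leqslant\Delta^{8g^2}$.

When Lemma \ref{cut} is applied to $(Y_l,f_l)$, we have
$[E_l:K]H/\hh\leqslant\Delta^{8r+10}$ and $D\delta\leqslant\Delta^{4r+5}$. Hence
for $s\geqslant1$,
$$
\max\big(d_p(x,Y_l),|f_l(x)|\big)\leqslant\eps(\Delta^{8r+11}s)
\ \Longrightarrow\ d_p\big(x,Y_l\cap\{f_l=0\}\big)\leqslant\eps(s).
$$
Build a chain by always choosing a component nearest to $x$, for as long as some
$f\in\mathcal F$ does not vanish on $Y_l$. There are at most $r+1$ cuts, and
$1+(r+1)(8r+11)\leqslant\rho$. So all the distances met are at most
$\eps(s_i/\Delta^\rho)=\eps(s_{i+1})<1$. In particular no cut is empty. The
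chain therefore ends inside $Y\cap\bigcap\psi_j^{-1}(Y')$, and we take for $W$ a
component that contains its last term.
\end{proof}

We also need two geometric lemmas. Let $Y\subsetneq A$ be irreducible of degree
$D$, with stabilizer $\Sigma$. The set $Y$ is cut out by forms of degree $D$.
Composing with the columns of $G$, we see that its translates are cut out in $A$
by forms of degree $2D$. B\'ezout's inequality then gives:
\begin{equation}\label{bez}
\text{any intersection of translates of $Y$ has degree at most $(2D)^g$.}
\end{equation}
This applies in particular to $\Sigma=\bigcap_{y\in Y}(Y-y)$.

\begin{lemme}\label{ap}
Let $W$ be a component of the set of $(x,y)\in A^2$ such that $x+j(y-x)\in Y$
for $0\leqslant j\leqslant g(2D)^g$. If ${\rm pr}_1W=Y$, then $y-x\in\Sigma$ on
$W$.
\end{lemme}
\begin{proof}
Put $b=(2D)^g$. Fix $u\in A(\C_p)$, and let
$Z_l=\bigcap_{0\leqslant j\leqslant l}(Y-ju)$ for $l\leqslant\infty$. We have
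$Z_\infty+u\subset Z_\infty$, and hence equality.

If $Z_l\neq Z_\infty$, we claim that
$\dim(Z_{l+b}\setminus Z_\infty)<\dim(Z_l\setminus Z_\infty)$. Otherwise let
$Z\not\subset Z_\infty$ be a component of $Z_{l+b}$ of the latter dimension. The
$b+1$ sets $Z+ju$, for $0\leqslant j\leqslant b$, are components of $Z_l$. By
(\ref{bez}) two of them coincide. Then $Z+ju\subset Y$ for all $j\geqslant0$,
which is a contradiction. Thus $Z_{gb}=Z_\infty$.

Consequently, for each $(x,y)\in W$ there is an algebraic subgroup $H$ with
$y-x\in H$ and $x+H\subset Y$. For fixed $H$ these conditions are closed. There
are countably many $H$ and $\C_p$ is uncountable, so a single $H$ works on all
of $W$. If ${\rm pr}_1W=Y$, then $H\subset\Sigma$.
\end{proof}

For the second lemma write $X^j\equiv\sum_{l<2g}a_{jl}X^l\pmod\chi$.

\begin{lemme}\label{finite}
Let $C\subset A=\Jac(C)$ have genus $g\geqslant2$. Let $T_j\in A$ be points with
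$T_j=0$ for $j<2g$. There are only finitely many $(P_0,\dots,P_{2g-1})\in A^{2g}$
such that
$$
\sum_la_{jl}P_l+T_j\in C\qquad\text{for }0\leqslant j<(2g+1)^6.
$$
\end{lemme}
\begin{proof}
We may work over $\C$. For a $g$-tuple $w=(w^1,\dots,w^g)$ of holomorphic
$1$-forms on a curve, let $\Wr(w)$ be the Wronskian of $w^1$ and $w^2$. It is a
holomorphic cubic differential, and $\Wr(cw)=c^2\,\Wr(w)$ for any function $c$.

Let $\omega$ be a basis of the holomorphic $1$-forms on $A$, which we also view
on $C$. Let $\Gamma\subset\PP^{g-1}$ be the canonical image of $C$. It is cut
out by forms of degree at most $4$ \cite[III.3]{ACGH}. There is a sextic form
$Q$ with $\Wr(\omega)^2=Q(\omega)$ on $C$. If $C$ is not hyperelliptic, this
follows from Max Noether's theorem. If it is, then $\Wr(\omega)^2$ is invariant
under the involution, so it comes from a section of $\CO(6)$ on the rational
normal curve $\Gamma$.

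Suppose that a smooth projective curve $Y$, of genus $g_Y$, has a non-constant
map to the set in question. For all $j\geqslant0$ put
$w_j=\sum_la_{jl}P_l^*\omega$. For $j<(2g+1)^6$, this is the pull-back of
$\omega$ by a map $Y\to C$. So $w_j$ satisfies the equations of $\Gamma$, and
$\Wr(w_j)^2=Q(w_j)$.

These are polynomial conditions of degree at most $6$ on the vector
$(a_{jl})_l$. The sequences obtained by evaluating such polynomials at these
vectors form a shift-invariant space of dimension at most $(2g+1)^6$. Hence the
conditions hold for all $j\geqslant0$.

Suppose that $\Wr(w_j)\neq0$. Then $w_j$ defines a non-constant map
$Y\to\Gamma$ of degree at most $2g_Y-2$. Away from finitely many points it has
local lifts $\xi$ to $C$, and $w_j=c\,\xi^*\omega$ for a function $c$. The
sextic equation gives $c^4=c^6$, so $c=\pm1$. Therefore
$$
\int_Y|w_j|^2\leqslant(2g_Y-2)\int_C|\omega|^2.
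$$
It follows that the whole sequence $\Wr(w_j)$ is bounded in the space of
holomorphic cubic differentials on $Y$. It satisfies a linear recurrence whose
characteristic roots are products of two roots of $\chi$, and these have modulus
greater than $1$. So the sequence is zero. But some $P_l$ is non-constant on
$Y$, and then $\Wr(w_l)=P_l^*\Wr(\omega)\neq0$.
\end{proof}

{\bf Proof of Theorem \ref{main}.} Let $T$ be a torsion point with
$d_p(T,V)\leqslant\mu_t(S)$, so that $d_p(T,V)\leqslant\eps(s_1)$. We show that
$T\in V$. A geometric component of $V$ has complexity at most
$N^5\deg V\leqslant\Delta_1$, by Lemma \ref{zhang}. So $(T,Y)$ has level $1$ for
some component $Y$.

{\it Step 1: inertia.} Suppose that $Y\subset V$ and that $(T,Y)$ has level
$i\leqslant2n+1$. Note that $i+2\leqslant L$. Let $\Sigma$ be the stabilizer of
$Y$. Let $I'$ be the group of elements of $I$ that preserve $Y$ and act
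trivially on $(A/\Sigma)[2p]$. Its index is at most
$\Delta_i(2p)^{4g^2}\leqslant\Delta_i^2$.

Assume that $I'$ does not fix the image of $T$ in $A/\Sigma$. Lemma
\ref{galois}(i) gives $\tau\in I'$ such that
$$
\tau T-T\notin\Sigma,\qquad T+j(\tau T-T)\in\tau^jT+\Sigma\quad(j\geqslant0).
$$
By (\ref{lip}), all the points $T+j(\tau T-T)$ are within
$\gamma^{-1}\eps(s_i)$ of $Y$. The pair $((T,\tau T),Y\times Y)$ has level
$i+1$, and the maps $x+j(y-x)$ of Lemma \ref{ap} have length at most
$\Delta_{i+1}$. Proposition \ref{step} yields a component $W$ of the set in that
lemma such that $((T,\tau T),W)$ has level $i+2$ and
$c(W)\leqslant\Delta_{i+1}^{8g^2}$.

If ${\rm pr}_1W=Y$, then $W$ lies in the subgroup $\{y-x\in\Sigma\}$. By Lemma
\ref{discrete} so does $(T,\tau T)$, which is false. Hence ${\rm pr}_1W$ is a
non-empty proper subvariety of $Y$. By (\ref{proj}), the pair
$(T,{\rm pr}_1W)$ has level $i+2$. We replace $Y$ by ${\rm pr}_1W$ and repeat.

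The dimension can drop at most $n$ times. We thus reach $Y\subset V$ such that
$(T,Y)$ has level $i\leqslant2n+1$ and $I'$ fixes $T$ modulo $\Sigma$.

{\it Step 2: the Frobenius relation.} Let $B$ be the identity component of
$\Sigma$, and let $B'$ be its complement with respect to the polarization. Then
$\#(B\cap B')=h^0(B,\Theta)^2\leqslant(\deg B)^2$ \cite[\S12.1]{BL}. Put
$b=[\Sigma:B]\cdot\#(B\cap B')$. By (\ref{bez}),
$b\leqslant(2\Delta_i)^{2g}\leqslant\Delta_i^{2g+1}$.

The rule $\lambda(P+P')=bP'$, for $P\in B$ and $P'\in B'$, defines an
endomorphism of $A$. It kills $\Sigma$, and $\lambda-b$ takes values in $B$. The
point $\lambda T$ is fixed by $I'$. By Lemma \ref{galois}(ii),
$\chi(\sigma)\lambda T$ has order at most $\Delta_i^{4g+5}$. So $\chi(\sigma)T$
is killed modulo $B$ by an integer $m'$ with
$1\leqslant m'\leqslant\Delta_i^{6g+6}$. As $B$ is divisible,
\begin{equation}\label{frob}
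\chi(\sigma)T\in U+B\quad\text{with }U\in A[m'],\qquad
[K(A[m']):K]\leqslant m'^{\,4g^2}\leqslant\Delta_{i+1}.
\end{equation}

Let $\phi$ be the companion matrix of $\chi$, acting on $A^{2g}$, and put
$$
\psi=\phi+(0,\dots,0,U),\qquad\bT=(T,\sigma T,\dots,\sigma^{2g-1}T),\qquad
Z_0=\prod_{l<2g}\sigma^lY.
$$
Then $\psi(\bT)\in\sigma\bT+B^{2g}$, and $\psi$ has length at most $\Delta_1$.
The variety $Z_0$ is stable under $B^{2g}$, and $(\bT,Z_0)$ has level $i+1$.

{\it Step 3: descent to a torsion coset.} Let $Z\subset Z_0$ be irreducible and
stable under $B^{2g}$, and suppose that $(\bT,Z)$ has level $l$, with
$i+1\leqslant l<L$. The variety $\sigma Z$ is also stable under $B^{2g}$. Hence
$d_p(\psi(\bT),\sigma Z)\leqslant\gamma^{-1}\eps(s_l)$. Proposition \ref{step}
gives a component $Z'$ of $Z\cap\psi^{-1}(\sigma Z)$ such that $(\bT,Z')$ has
level $l+1$. Since $B$ is connected, $Z'$ is again stable under $B^{2g}$.

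Start from $Z_0$ and iterate. After at most $2g\dim Y+1$ applications we find
$Z'=Z$. These applications are permitted provided that
\begin{equation}\label{budget}
i+2+2g\dim Y\leqslant L,
\end{equation}
which holds for $L=2(g+1)n+3$.

At this point $\psi(Z)\subset\sigma Z$, with equality because $\phi$ is an
isogeny. Choose $a\geqslant1$ with $\sigma^aZ=Z$. Then $\phi^a(Z)$ is a torsion
translate of $Z$. No root of $\chi$ is a root of unity, so $Z$ is a torsion
coset by Lemma \ref{pr}. Lemma \ref{discrete} now gives $\bT\in Z\subset Z_0$.
Hence $T\in Y\subset V$.

{\it Step 4: curves.} Let $V=C\subset\Jac(C)$ and $L=5$. If Step 1 ends with a
point, then $i=3$ and (\ref{budget}) holds. Otherwise $Y=C$, $i=1$ and $B=0$. By
(\ref{frob}),
$$
\sigma^jT=\sum_la_{jl}\,\sigma^lT+T_j\qquad\text{with }T_j\in A[m'].
$$
All these points are within $\eps(s_1)$ of $C$. For $j<(2g+1)^6$, the
corresponding affine maps have length at most
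$1+(2q)^{2gj}\leqslant\Delta_2$. By Proposition \ref{step} and Lemma
\ref{finite}, there is a point $Z\in Z_0$ such that $(\bT,Z)$ has level $3$.
Started from $Z$, Step 3 needs only one application. So again $T\in V$. \qed

{\bf Proof of Proposition \ref{inv}.} Below, $c$ denotes various effectively
computable numbers that depend only on $g$. They absorb the differences between
the usual normalizations of the heights.

The theorem of Bost and David \cite[Cor. 1.3]{Pa}, with $r=2$, states that
\begin{equation}\label{paz}
\big|h_\theta(A)-\tfrac12\hF(A)\big|\leqslant c\log(2+h_\theta(A)).
\end{equation}
This gives the first inequality.

For the second, we may assume that the reduction is bad. The monodromy pairing
of $A_F$ defines a Euclidean lattice of rank $r\leqslant g$, whose discriminant
is the order of the group of components. Let $J$ be the mean of the squared norm
over its Voronoi cell. Comparison with a ball of the same volume gives
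$m\leqslant(cJ)^r$. De Jong and Shokrieh \cite[Th. A]{dJS} express $\hF(A)$, up
to a constant multiple of $g$, as a sum of non-negative terms. One of these
terms is $J\log q/[K:\Q]$. Hence $J\leqslant c\,[K:\Q]\,h_0$.

For a curve we have $\deg V=4\,\Theta\cdot C=4g$. Let $\omega_a^2$ and
$\omega_{\rm Ar}^2$ be the admissible and Arakelov self-intersections of the
dualizing sheaf, divided by $[K:\Q]$. By Zhang's formula for the height of
$j(C)$ and his theorem on successive minima (\cite{Zh1,Zh2}; see also
\cite{dJ}), the essential minimum of $\NT$ on $j(C)$ is at most
$\omega_a^2+\NT(j(\omega_C))$. We also have
$\omega_a^2\leqslant\omega_{\rm Ar}^2$ \cite{Zh1}. Noether's formula and Wilms's
bound $\delta\geqslant-c$ for Faltings's invariant \cite{Wi} give
$\omega_{\rm Ar}^2\leqslant12\,\hF(A)+c$. Finally
$h(P)\leqslant4\,\NT(P)+h_\theta(A)+g$ by (\ref{tate}). \qed

\section{The curves $z^2=x^5+sx^3+1$}

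Let $C_s$ be this curve and $J_s$ its Jacobian. The curve $C_0$ is geometrically
the example treated in \cite{Ro}. Fix a prime $p\equiv-1\pmod5$.

{\it Dependence on the height.} Take $s=p^l$ with $l\geqslant1$, and embed $C_s$
by means of the point at infinity. The reduction is good, and $K=\Q(J_s[24])$
has bounded degree. Thomae's formula and (\ref{paz}) give $h_0=O(l)$, and
$j(\omega_{C_s})=0$. So (\ref{curve}) reads $-\log d_p(T,C_s)=O(l)$. We show
that this order is attained.

On $C_0$ the function $z-1$ has divisor $5(0,1)-5\infty$. So the point $(0,1)$
of $C_s$ is killed by $5$ modulo $s$. As the $5$-torsion is \'etale, there is
$T\in J_s(\Q_p)[5]$ congruent to $(0,1)$ modulo $s$.

Suppose that $T$ lies on $C_s$. Its abscissa $a$ is divisible by $s$. A function
with divisor $5T-5\infty$ can be written $z-v(x)$ with $\deg v\leqslant2$.
Taking its norm gives
$$
v^2=x^5+sx^3+1-(x-a)^5\equiv1+sx^3+5ax^4\pmod{s^2}.
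$$
Then $\pm v=1+sv_1$ with $v_1$ integral, so $v^2\equiv1+2sv_1\pmod{s^2}$. The
right side has no term in $x^3$, which is a contradiction. Therefore
$$
0<d_p(T,C_s)\leqslant p^{-l},
$$
and $h_0$ cannot be replaced by $o(h_0)$ in (\ref{curve}).

{\it Dependence on $q$.} Now keep $C_0$ fixed and move the base point. Let
$K_0=\Q(J_0[24])$. Let $F_1$ be an unramified extension of $\Q_pK_0$ whose
residue field has large cardinality $q_1$. Let $F$ be the compositum of the
quadratic extensions of $F_1$, so that $q=q_1^2$.

The Cartier--Manin matrix of $C_0$ modulo $p$ is zero, because $p\equiv-1\pmod5$.
So the group $J_0(\mathbb F_{q_1})$ has order prime to $p$. It has at most four
generators and at least $(\sqrt{q_1}-1)^4$ elements. Hence $J_0(F_1)$ contains a
torsion point $T$ of order at least $\sqrt{q_1}-1$.

By Riemann--Roch, $T=[P-P']$ with $P,P'\in C_0(F)$. There are at most two such
pairs over $\C_p$, so they are algebraic over $\Q$. By Masser's theorem
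\cite{Ma}, the degree of a torsion point of $J_0$ grows at least like a fixed
positive power of its order. After replacing $T$ by $-T$ if necessary, the
abscissa $\alpha$ of $P'$ therefore has degree greater than $q^c$ over $\Q$,
with $c>0$ independent of $q$.

Let $P_0$ tend to $P'$ through transcendental points of $C_0(F)$. Put
$K=K_0(P_0)$ and $V=C_0-P_0$. Let $t$ be $x(P_0)$ if $|\alpha|\leqslant1$, and
$1/x(P_0)$ otherwise. The numbers $e$, $m$, $\deg V$, $[K:\Q(t)]$,
$h_\theta(J_0)$ and $h(V)$ are bounded independently of $P_0$ and $q$.

We have $T\notin V$ because $P_0$ is transcendental, and $d_p(T,V)\to0$. On the
other hand $\mu_t(q^c)$ tends to a positive limit, since no non-zero integer
polynomial of degree at most $q^c$ vanishes at $\alpha^{\pm1}$. So Theorem
\ref{main} becomes false if $S$ is replaced by $q^c$.

\begin{thebibliography}{99}\small
\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris,
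{\it Geometry of algebraic curves I}, Springer, 1985.
\bibitem{BL} C. Birkenhake, H. Lange, {\it Complex abelian varieties}, 2nd ed.,
Springer, 2004.
\bibitem{Bo} J. Boxall, Sous-vari\'et\'es alg\'ebriques de vari\'et\'es
semi-ab\'eliennes sur un corps fini, in {\it Number theory (Paris, 1992--1993)},
Cambridge Univ. Press, 1995.
\bibitem{CM} H. Chen, A. Moriwaki, {\it Arakelov geometry over adelic curves},
Lecture Notes in Math. 2258, 2020.
\bibitem{Co} C. Corpet, Torsion subschemes and the Tate--Voloch conjecture over
$p$-adic fields, arXiv:1309.7237.
\bibitem{SGA} A. Grothendieck et al., {\it SGA 7 I}, Lecture Notes in Math. 288,
1972.
\bibitem{Hr} E. Hrushovski, The Manin--Mumford conjecture and the model theory
of difference fields, {\it Ann. Pure Appl. Logic} 112 (2001).
\bibitem{dJ} R. de Jong, N\'eron--Tate heights of cycles on jacobians,
{\it J. Algebraic Geom.} 27 (2018).
\bibitem{dJS} R. de Jong, F. Shokrieh, Faltings height and N\'eron--Tate height
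of a theta divisor, {\it Compositio Math.} 158 (2022).
\bibitem{Ma} D. Masser, Small values of the quadratic part of the N\'eron--Tate
height on an abelian variety, {\it Compositio Math.} 53 (1984).
\bibitem{Mo} A. Moriwaki, Arithmetic height functions over finitely generated
fields, {\it Invent. Math.} 140 (2000).
\bibitem{Mu} D. Mumford, {\it Tata lectures on theta I}, Birkh\"auser, 1983.
\bibitem{Ne} Yu. Nesterenko, Chapter 3 of {\it Introduction to algebraic
independence theory}, Lecture Notes in Math. 1752, 2001.
\bibitem{Pa} F. Pazuki, Theta height and Faltings height, {\it Bull. Soc. Math.
France} 140 (2012).
\bibitem{Ph} P. Philippon, Crit\`eres pour l'ind\'ependance alg\'ebrique,
{\it Publ. Math. IH\'ES} 64 (1986).
\bibitem{PR} R. Pink, D. R\"ossler, On Hrushovski's proof of the Manin--Mumford
conjecture, {\it Proc. ICM (Beijing, 2002)}, vol. I.
\bibitem{Po} B. Poonen, $p$-adic interpolation of iterates, {\it Bull. London
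Math. Soc.} 46 (2014).
\bibitem{Ro} D. R\"ossler, On the $p$-adic distance between a point of finite
order and a curve of genus higher or equal to two, arXiv:0804.3747.
\bibitem{Sc1} T. Scanlon, $p$-adic distance from torsion points of semi-abelian
varieties, {\it J. reine angew. Math.} 499 (1998).
\bibitem{Sc2} T. Scanlon, The conjecture of Tate and Voloch on $p$-adic
proximity to torsion, {\it Int. Math. Res. Not.} (1999).
\bibitem{Si} A. Silverberg, Fields of definition for homomorphisms of abelian
varieties, {\it J. Pure Appl. Algebra} 77 (1992).
\bibitem{TV} J. Tate, J. F. Voloch, Linear forms in $p$-adic roots of unity,
{\it Int. Math. Res. Not.} (1996).
\bibitem{Vo} J. F. Voloch, The $p$-adic distance of special points to
subvarieties, arXiv:2510.08786.
\bibitem{Wi} R. Wilms, New explicit formulas for Faltings' delta-invariant,
{\it Invent. Math.} 209 (2017).
\bibitem{Zh1} S. Zhang, Admissible pairing on a curve, {\it Invent. Math.} 112
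(1993).
\bibitem{Zh2} S. Zhang, Small points and adelic metrics, {\it J. Algebraic
Geom.} 4 (1995).
\end{thebibliography}
\end{document}
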